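# Generic failure of perpetual adiabatic invariance, and the Berry phase, in several degrees of freedom

Claude

*Autonomous unpublished manuscript*

**Abstract.** Arnold proved in 1962 that the action of a nonlinear system with one degree of freedom stays nearly constant for all time when the parameters vary slowly and periodically. We prove that the opposite holds for generic convex integrable systems with $n\ge2$ degrees of freedom. In any given bounded region of actions, for an open and dense set of systems and every sufficiently small slowness $\delta$, no KAM torus survives, and every path is followed by a true orbit at a speed of order $\delta^{3/2}$. This speed cannot be improved in general. The Berry phase nevertheless survives. We prove in every dimension the formula, proposed by Evans and Gomes, that makes it the first coefficient of Mather's $\alpha$-function. For integrable families the next term has order $\delta^{3/2}$, and we compute it.

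## 1. Introduction

The Berry phase and the Hannay angle rest on the premise that the actions of an integrable system are conserved while its parameters move slowly around a loop. For one degree of freedom, Arnold [1] proved this for all time. Siburg [18] recently showed that the minimal action then has an asymptotic power series in the slowness, whose first coefficient is the Berry phase. With more degrees of freedom, the frequency vector crosses a dense set of resonances in every cycle, and both arguments break down. This paper treats that case.

### 1.1 Setting

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$ and $S^1=\mathbb R/\mathbb Z$. We study

$$H=h(I,s)+\varepsilon f(\theta,I,s),\qquad s=\delta t\in S^1,\quad(\theta,I)\in\mathbb T^n\times\mathbb R^n.\tag{1}$$

A *system* is a pair $(h,f)$ of $C^\infty$ functions with $\gamma_0\le\partial_I^2h\le\gamma_0^{-1}$ for some $\gamma_0>0$, and with $f$ bounded in $C^2$. A convex Hamiltonian given only on a convex domain of actions can be put in this form by changing it outside a compact set.

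The case $\varepsilon=\delta$ is that of Arnold, Hannay and Berry. A slowly traversed loop of integrable systems takes this form in a loop $\Phi_s$ of action–angle charts, where $f$ is the Hamiltonian generating $\Phi_s^{-1}\circ\Phi_0$ [2]. Allowing $\varepsilon\ge\delta$ includes non-integrable frozen systems, with $\varepsilon$ fixed and $\delta\to0$.

Mather's function $\alpha_\delta(c)$ is the constant for which

$$\delta\,\partial_sW+H(\theta,c+\partial_\theta W,s)=\alpha_\delta(c)\tag{2}$$

has a viscosity solution on $\mathbb T^n\times S^1$. By an *invariant torus of class $c$* we mean the graph of $c+\partial_\theta W$ for a $C^1$ solution $W$.

Write
$$\omega=\partial_Ih,\qquad A=\partial_I^2h,\qquad f=\sum_lf_l(I,s)e^{il\cdot\theta},\qquad g=f-f_0,\qquad \Sigma=\{l\ne0:f_l\not\equiv0\}.$$
A *crossing* of $c\in\mathbb R^n$ is a pair $(k,s)$, with $k\in\mathbb Z^n$ primitive and taken up to sign, such that $k\cdot\omega(c,s)=0$ and $b:=k\cdot\partial_s\omega(c,s)\neq0$. We attach to it

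$$a=A(c,s)k\cdot k,\qquad F(\phi)=\sum_{j\ne0}f_{jk}(c,s)e^{ij\phi}.$$

The crossing is *active* if $F\not\equiv0$ and $l\cdot\omega(c,s)\ne0$ for all $l\in\Sigma\setminus\mathbb Zk$.

We call $c$ *scattering* if the vectors $k$ of its active crossings span $\mathbb R^n$. We call it *strongly scattering* if this remains true using only crossings for which $F$ has a unique maximum point. No condition is imposed on the other resonances.

### 1.2 Destruction of the adiabatic invariants

Put $\kappa=\min(\sqrt\varepsilon,\ \varepsilon/\sqrt\delta)$.

**Theorem A.** *Let $\mathcal C$ be a compact set of scattering points. There is a constant $C$ with the following property. Let $\varepsilon\le1/C$ and $\delta>0$, and assume one of:*

- *(a) $\varepsilon=\delta$;*
- *(b) $\varepsilon\ge\delta$, and all points of $\mathcal C$ are strongly scattering;*
- *(c) $C\delta^{3/2}\le\varepsilon\le\delta$, and either $n=2$ or $\Sigma$ is finite.*

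*Then:*

1. *For every sequence $(c_j)_{j\in\mathbb Z}$ in $\mathcal C$ with $|c_{j+1}-c_j|\le\kappa/C$, there is an orbit of (1) with*
$$|I(t)-c_j|\le C\sqrt\varepsilon\qquad\text{for } j\le\delta t\le j+1,\ j\in\mathbb Z.$$
2. *There is no invariant torus of any class $c\in\mathcal C$.*

*In cases (a) and (b), the conclusions persist under perturbations of $(h,f)$ that are $C^2$-small over a neighbourhood of $\mathcal C$.*

For $\varepsilon=\delta$, every path $\Gamma:\mathbb R\to\mathcal C$ with Lipschitz constant at most $1/C$ is therefore followed by an orbit:
$$I(t)=\Gamma(\delta^{3/2}t)+O(\sqrt\delta)\qquad\text{for all }t\in\mathbb R.$$

**Theorem B.** *Let $n\ge2$, let $\mathcal C$ be any compact set, and let $(h,f)$ be any system. There are arbitrarily small trigonometric polynomials $\xi(s)$ and $P(\theta)$ such that every point of $\mathcal C$ is strongly scattering for $(h+\xi\cdot I,\ f+P)$.*

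*Hence conclusions 1 and 2 hold for all $0<\delta\le\varepsilon\le1/C$, with $C$ depending on the system, on an open and dense set of systems. This is true in the $C^r$ topology ($2\le r\le\infty$) and in the analytic topology, taken over a neighbourhood of $\mathcal C$. They also hold for a $C^\infty$ open and dense set of loops $(h,\Phi)$ of integrable systems.*

For the next statements we need the condition

$$|l\cdot\omega(c,s)|+|l\cdot\partial_s\omega(c,s)|\ge\gamma|l|^{-\nu}.\tag{D}$$

Call $c$ *typical* if (D) holds for some $\gamma,\nu>0$, all $s$ and all $l\in\mathbb Z^n\setminus\{0\}$, and if $\omega(c,s)$ is never orthogonal to two independent integer vectors. For every system, almost every $c$ is typical (Lemma 3).

**Proposition C (sharpness).**

1. *If $c$ is typical and both $\delta$ and $\varepsilon\delta^{-3/2}$ are small enough, there are invariant tori with classes within $O(\delta)$ of $c$.*
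2. *Let $n=2$ and $\varepsilon=\delta$. Suppose $\det(\omega,\ \partial_s\omega-A\,\partial_\theta f)\neq0$ over a compact set of actions. Orbits over that set satisfy $|I(t)-I(t')|\le C\sqrt\delta$ for $|t-t'|\le1/\delta$.*

Thus in case (c) the tori break up at $\varepsilon\asymp\delta^{3/2}$. Part 2 is the classical two-frequency estimate of Arnold and Neishtadt [2]. It shows that the speed $\delta^{3/2}$ is optimal on an open set of systems. For example, take
$$h=\tfrac12|I|^2+I_1\cos2\pi s+I_2\sin2\pi s,\qquad f=\mu(\sin2\pi s\,\cos\theta_1+\cos2\pi s\,\cos\theta_2)$$
with small $\mu\ne0$. Both Theorem A and part 2 apply on $|I|\le\frac12$ to this system and to all nearby ones.

### 1.3 The Berry phase

The next theorem assumes no integrability. Let $H(x,p,s)$ be smooth on $T^*\mathbb T^n\times S^1$, with $\gamma_0\le\partial_p^2H\le\gamma_0^{-1}$ and $|\partial_xH|\le C(1+|p|)$. Let $\bar H(c,s)$ be the frozen effective Hamiltonian, and put $\Lambda_0(c)=\int_0^1\bar H(c,s)\,ds$.

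**Theorem D (the Evans–Gomes formula).** *Fix $c$. Let $v$ be Lipschitz on $\mathbb T^n\times S^1$, and let each $v(\cdot,s)$ be a viscosity solution of $H(x,c+\partial_xv,s)=\bar H(c,s)$. Assume that:*

- *for almost every $s$ the frozen system has a unique Mather measure of class $c$, with projection $\mu_s$;*
- *$\partial_sv$ has a bounded Borel representative that is continuous at $\mu_s\,ds$-almost every point.*

*Then, with this representative,*
$$\alpha_\delta(c)=\Lambda_0(c)+\delta K(c)+o(\delta),\qquad K(c)=\int_0^1\!\!\int\partial_sv\,d\mu_s\,ds .$$

For (1) with $\varepsilon=\delta$, the corresponding quantities are $\Lambda_0=\int_0^1h(c,s)\,ds$ and $K=\int_0^1f_0(c,s)\,ds$. Define

$$\mathcal R(a,b,F)=\sup_{\psi'\in L^2(\mathbb R)}\int_{\mathbb R}\Big[F\big(\psi(\sigma)+\tfrac12b\sigma^2\big)-\frac{\psi'(\sigma)^2}{2a}\Big]d\sigma .$$

The improper integral converges by (8) below.

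**Theorem E.** *Let $\varepsilon=\delta$. For every typical $c$,*
$$\alpha_\delta(c)=\Lambda_0(c)+\delta K(c)+\delta^{3/2}R(c)+o(\delta^{3/2}),\qquad R(c)=\sum_{\text{crossings of }c}\mathcal R(a,b,F)<\infty .$$
*Moreover, $R(c)>0$ if and only if $c$ has an active crossing.*

So the power series of [18] generically stops at the Berry phase when $n\ge2$. The Hannay angle $\nabla K$ survives after averaging in $c$. Indeed, $|\alpha_\delta-\Lambda_0|\le\delta\|f\|_\infty$, so dominated convergence gives $(\nabla\alpha_\delta-\nabla\Lambda_0)/\delta\to\nabla K$ as distributions.

### 1.4 Previous work and method

Over *one* cycle, multi-frequency averaging shows that the actions are nearly conserved for most initial data [2, 16]. Golin, Knauf and Marmi [12] justified the Hannay angle in that sense. The formula of Theorem D was proposed formally in [10, (6.19)], and proved in [18] for $n=1$ in the rotational regime.

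Over *many* cycles, repeated passage through resonance has long been expected to destroy the invariants, following Chirikov [6]. Neishtadt and Vasiliev [17] describe the two-frequency theory, where the independence of successive passages rests on a heuristic criterion. Dolgopyat [8] proved a Markov limit theorem for systems with periodic fast motion. Drift and shadowing theorems are known when the frozen system has hyperbolic orbits with transverse connections [4, 11], which integrable systems lack. The generic Arnold diffusion theorems [3, 5] concern a fixed forcing period, or an autonomous system, as $\varepsilon\to0$. To my knowledge, no earlier theorem gives drift of order one, or the absence of all tori, for a generic loop of integrable systems.

Our key step is that action minimizers must avoid a certain phase at the moment they cross an active resonance (Lemma 5). Mather's method of changing the cohomology class [15] then moves the action by order $\kappa$ in the direction $k$. Minimality controls the passage through all the other resonances (Lemma 1), so their density causes no difficulty. The results concern the existence of orbits. We make no claim about the statistics of Lebesgue-typical orbits.

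## 2. Basic estimates

All classes $c$ lie in a fixed ball, $\varepsilon$ is small, and $\delta\le1$. The letter $C$ denotes constants independent of $\varepsilon$ and $\delta$.

### 2.1 Minimizers

Let $L$ be the Lagrangian of (1), and put
$$L_c=L-c\cdot\dot\theta+h(c,s),\qquad w=\dot\theta-\omega(c,s).$$
Then $L_c+\varepsilon f(\theta,c,s)$ is the Legendre transform, evaluated at $w$, of a function
$$p\mapsto h(c+p,s)-h(c,s)-\omega(c,s)\cdot p+O(\varepsilon|p|).$$
Uniform convexity gives

$$C^{-1}|w|^2-C\varepsilon^2\le L_c+\varepsilon f(\theta,c,s)\le C|w|^2+C\varepsilon^2.\tag{3}$$

The maximizing $p$ is $O(|w|+\varepsilon)$. So for $w=O(\sqrt\varepsilon)$ and $\varepsilon\to0$, Taylor's formula gives

$$L_c=\tfrac12A^{-1}w\cdot w-\varepsilon f(\theta,c,s)+o(|w|^2)+O(\varepsilon|w|+\varepsilon^2).\tag{4}$$

Both estimates are uniform along a sequence of systems converging in $C^2$.

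Let $c(t)$ be piecewise constant, with jump times $t_i$ at least $\varepsilon^{-1/2}$ apart. Let $V_i\in C^\infty(\mathbb T^n)$ satisfy $\|V_i\|_{C^1}\le\sqrt\varepsilon$. Consider

$$\mathcal A(\theta)=\int L_{c(t)}(\theta,\dot\theta,\delta t)\,dt+\sum_iV_i(\theta(t_i)).\tag{5}$$

A *minimizer* on an interval minimizes $\mathcal A$ among all absolutely continuous curves in $\mathbb T^n$ with the same endpoints, in all homotopy classes. Minimizers exist by Tonelli's theorem. Between the times $t_i$ they are orbits of (1), with $I=\partial_{\dot\theta}L$. The first variation at $t_i$ gives

$$I(t_i+)-I(t_i-)=c(t_i+)-c(t_i-)+\nabla V_i(\theta(t_i)).\tag{6}$$

**Lemma 1.** *A minimizer on an interval of length at least $\varepsilon^{-1/2}$ satisfies $|I(t)-c(t)|+|w(t)|\le C\sqrt\varepsilon$ throughout.*

*Proof.* Let $J$ be any subinterval of length $\varepsilon^{-1/2}$. Its endpoint values can be joined in $\mathbb T^n$ by a curve with $w$ constant and of size $O(\sqrt\varepsilon)$. By (3), this curve has action $O(\sqrt\varepsilon)$. So the minimizer has $\int_J|w|^2dt\le C\sqrt\varepsilon$.

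Hence $w$, and with it $I-c$, is $O(\sqrt\varepsilon)$ at some point of $J$. Since $\dot I=O(\varepsilon)$, and the jumps of $I-c$ are $O(\sqrt\varepsilon)$ by (6), the same holds on all of $J$. ∎

### 2.2 Oscillatory integrals

Let $z,\phi$ be real functions and $G$ a complex function on an interval $J$. Put $m=(1+z^2)^{-1/2}$ and $q=zm^2$. Then $m^2+qz=1$, $|q|\le m$ and $|q'|\le|z'|m^2$. Integrating the identity
$$Ge^{i\phi}=(-iqGe^{i\phi})'+\big[m^2G-q(\phi'-z)G+i(qG)'\big]e^{i\phi}$$
gives, with norms taken on $J$,

$$\Big|\int_JGe^{i\phi}\Big|\le\|G\|_\infty\Big(2\|m\|_\infty+(1+\|z'\|_\infty)\|m\|_2^2+\|m\|_2\|\phi'-z\|_2\Big)+\|m\|_2\|G'\|_2.\tag{7}$$

Let $F\in C^\infty(\mathbb T)$ have mean zero and let $b\ne0$. Apply (7) to the $j$-th harmonic of $F$ with $z=jb\sigma$, and sum over $j$. For $T\ge0$ and any bounded interval $J\subset\{|\sigma|\ge T\}$ we get

$$\Big|\int_JF(\psi+\tfrac12b\sigma^2)\,d\sigma\Big|\le C(1+T)^{-1/2}\big(1+\|\psi'\|_{L^2(J)}\big).\tag{8}$$

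In particular,
$$\mathcal F(\phi)=\int_{\mathbb R}F(\phi+\tfrac12b\sigma^2)\,d\sigma$$
is continuous and has mean zero. Its Fourier coefficients are those of $F$ multiplied by nonzero Fresnel integrals. Therefore

$$\min\mathcal F<0<\max\mathcal F\qquad\text{if }F\not\equiv0.\tag{9}$$

For a curve $\theta$ we will often use the time $\sigma=\sqrt\delta\,t$ and the quantities
$$u=w/\sqrt\delta,\qquad E=\|u\|_{L^2(d\sigma)}.$$

**Lemma 2.** *Suppose (D) holds for all $l\in\Sigma$ and all $s$ in an interval $S$ of length at most $1$. There are constants $C_l$, depending only on the system and on $\gamma,\nu$, and decaying faster than any power of $|l|$, with the following property. If $J\subset S/\sqrt\delta$ is an interval on which $|l\cdot\omega(c,s)|\ge T\sqrt\delta$, where $T\ge0$ and $l\ne0$, then for every curve $\theta$,*
$$\Big|\int_Jf_l(c,s)e^{il\cdot\theta}\,d\sigma\Big|\le C_l(1+T)^{-1/2}(1+E).$$

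*Proof.* Let $\gamma_l=\gamma|l|^{-\nu}$. Divide $S$ into $O(|l|/\gamma_l)$ intervals on which $l\cdot\partial_s\omega$ varies by at most $\gamma_l/4$. On each one that meets $\{|l\cdot\omega|\le\gamma_l/2\}$ we have $|l\cdot\partial_s\omega|\ge\gamma_l/4$. Hence
$$|\{s\in S:|l\cdot\omega|\le r\}|\le M_lr\quad\text{for all }r>0,$$
with $M_l$ polynomial in $|l|$.

For $z=l\cdot\omega/\sqrt\delta$ this reads $|\{\sigma:|z|\le r\}|\le M_lr$. A dyadic sum gives $\|m\|_2^2\le CM_l/(1+T)$.

Now apply (7) with $G=f_l$ and $\phi=l\cdot\theta$. Here $z'=l\cdot\partial_s\omega$, $\phi'-z=l\cdot u$ and $\|G'\|_2\le\delta^{1/4}\|\partial_sf_l\|_\infty$. The claim follows because $f_l$ and $\partial_sf_l$ decay rapidly. ∎

**Lemma 3.** *Almost every $c$ is typical.*

*Proof.* For each $s$, the map $c\mapsto\omega(c,s)$ is a diffeomorphism. Two independent resonances therefore define a submanifold of codimension two in $(c,s)$. Its projection to the $c$-space is a null set.

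Next suppose $|l\cdot\omega|+|l\cdot\partial_s\omega|\le r^2|l|$ at some $s$, where $r\le1$. Then $|l\cdot\omega|\le Cr^2|l|$ at some point of a fixed grid of mesh $r$ in $S^1$. For each grid point, this confines $c$ to a subset of our ball of measure $O(r^2)$. The total measure is $O(r)$. Take $r=r_0|l|^{-n-1}$, sum over $l$, and let $r_0\to0$. ∎

## 3. The pendulum with constant torque

Let $F\in C^\infty(\mathbb T)$ have mean zero, let $a>0$, and let $\beta\in\mathbb R$. Call a Lipschitz function $\psi:\mathbb R\to\mathbb R$ a *global minimizer* if on every compact interval it minimizes

$$\int\Big[\frac{\psi'^2}{2a}-F(\psi+\tfrac12\beta\tau^2)\Big]d\tau\tag{10}$$

among Lipschitz functions with the same endpoint values modulo $2\pi$.

**Lemma 4.** *Suppose that $\beta\ne0$ and $F\not\equiv0$, or that $\beta=0$ and $F$ has a unique maximum point. Then some $\phi_*\in\mathbb T$ is not the value $\psi(0)$ of any global minimizer.*

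*Proof.* **Case $\beta=0$.** Add $\max F$ to the integrand to make it nonnegative. Compare $\psi$ with a curve that moves to the maximum point in unit time, waits there, and leaves in unit time. This shows that $\psi$ has finite total action.

So $\psi$ approaches the maximum point, modulo $2\pi$, along some sequences $\tau\to\pm\infty$. The same comparison between those times shows that the total action is zero. Thus $\psi$ rests at the maximum point, and any other $\phi_*$ will do.

**Case $\beta\neq0$.** By reflection we may assume $\beta>0$. On $[-T,T]$, compare $\psi$ with an affine function of slope $O(1/T)$. By (8), $\|\psi'\|_2^2\le C(1+\|\psi'\|_2)$ uniformly in $T\ge1$. So $\psi'\in L^2(\mathbb R)$. Since $\psi''$ is bounded by the Euler–Lagrange equation,
$$\psi'(\tau)\to0\quad\text{as }\tau\to\pm\infty.$$

The function $\phi=\psi+\frac12\beta\tau^2$ solves the autonomous equation
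$$\phi''=U'(\phi),\qquad U(x)=\beta x-aF(x).$$
Its derivative $\phi'$ changes sign. If $\phi'(\tau_0)=0$, then $\phi'$ is odd about $\tau_0$, so
$$\psi'(\tau_0+r)+\psi'(\tau_0-r)=-2\beta\tau_0.$$
Letting $r\to\infty$ gives $\tau_0=0$. Hence $\phi'(0)=0$ and $\phi'>0$ on $(0,\infty)$. Since $\phi$ is not constant, $U'(\phi(0))>0$.

Suppose every phase occurs as $\psi(0)$. Then $U'>0$ everywhere, and $(U^{-1})'=1/\beta+\varrho$, where $\varrho$ is smooth, $2\pi\beta$-periodic and of mean zero. Put $e=U(\phi(0))$. Conservation of energy gives $\phi=U^{-1}(e+\phi'^2/2)$. Integrating $d\tau=d\phi/\phi'$, we obtain for $\tau>0$
$$-\psi'(\tau)=\beta\tau-\phi'(\tau)=\beta\int_0^{\phi'(\tau)^2/2}\frac{\varrho(e+r)}{\sqrt{2r}}\,dr .$$

Therefore $\int_0^\infty\varrho(e+r)r^{-1/2}dr=0$ for every $e\in\mathbb R$. This integral converges uniformly in $e$, by Dirichlet's test, so we may take Fourier coefficients in $e$. Since $\int_0^\infty e^{ijr/\beta}r^{-1/2}dr\ne0$ for $j\neq0$, we get $\varrho=0$. Then $F\equiv0$, a contradiction. ∎

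## 4. The forbidden phase

Put $\lambda=\delta/\varepsilon$, and fix a metric on the compact interval $[0,\infty]$.

**Lemma 5.** *Let $(k,s_*)$ be an active crossing of $c_*$, and let $\lambda_*\in[0,\infty]$. If $\lambda_*=0$, assume that $F$ has a unique maximum point. If $\lambda_*=\infty$, assume that $n=2$ or that $\Sigma$ is finite. Then there are $\phi_*\in\mathbb T$ and $\rho\in(0,1)$ with the following property. Suppose that*

- *$\varepsilon\le\rho$ and $\delta\le\rho^2\kappa$;*
- *$(c_-,\delta t_0,\lambda)$ is $\rho$-close to $(c_*,s_*,\lambda_*)$, and $k\cdot\omega(c_-,\delta t_0)=0$;*
- *$|c_+-c_-|+\|V\|_{C^1}\le\rho\kappa$.*

*Consider (5) on the window $|t-t_0|\le1/(\rho\kappa)$, with a single jump from $c_-$ to $c_+$ and the single term $V$, both at $t_0$. Then every minimizer satisfies*
$$\operatorname{dist}(k\cdot\theta(t_0),\phi_*)>\rho .$$
*If $\lambda_*<\infty$, the same holds for every system whose difference from $(h,f)$ has $C^2$ norm at most $\rho$.*

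*Proof.* In each case we specify $\phi_*$ and argue by contradiction. We thus have a sequence of data and minimizers with $\rho\to0$ and $k\cdot\theta(t_0)\to\phi_*$. All limits are taken along this sequence. On the window, $|s-\delta t_0|\le\rho$, so $(c(t),s)\to(c_*,s_*)$ uniformly, and

$$k\cdot\omega(c(t),s)=(b+o(1))\,\delta(t-t_0)+O(\rho\kappa).\tag{11}$$

**Case $\lambda_*<\infty$.** Take $\phi_*$ from Lemma 4 with $\beta=\lambda_*b$. Put
$$\tau=\sqrt\varepsilon\,(t-t_0),\qquad y(\tau)=\theta(t)-\int_{t_0}^t\omega(c(t'),\delta t')\,dt'.$$
The windows exhaust the $\tau$-axis. By Lemma 1 the curves $y$ are uniformly Lipschitz. A subsequence converges locally uniformly to some $y_\infty:\mathbb R\to\mathbb T^n$, with $k\cdot y_\infty(0)=\phi_*$.

*Step 1: the limit functional.* Consider any uniformly Lipschitz sequence of curves $y$ on $[-T,T]$, and the corresponding curves $\theta$. By (11),
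$$k\cdot\theta=k\cdot y+\tfrac12\beta\tau^2+o(1).$$
Also $\sqrt\varepsilon\,d\theta/d\tau\to\omega_*:=\omega(c_*,s_*)$ uniformly. So for each $l$,
$$(l\cdot\omega_*)\int_{-T}^Te^{il\cdot\theta}d\tau=-i\sqrt\varepsilon\,\big[e^{il\cdot\theta}\big]_{-T}^T+o(1)=o(1).$$
The crossing is active, and the Fourier series of $f(\cdot,c_*,s_*)$ converges absolutely. Hence only the harmonics in $\mathbb Zk$ contribute in the limit. With $A=A(c_*,s_*)$, estimate (4) gives

$$\varepsilon^{-1/2}\mathcal A=\int_{-T}^T\Big[\tfrac12A^{-1}y'\cdot y'-F(k\cdot y+\tfrac12\beta\tau^2)\Big]d\tau-2Tf_0(c_*,s_*)+o(1).\tag{12}$$

A Lipschitz competitor for $y_\infty$ becomes a competitor for our minimizers after adding affine functions that tend to zero. The integral in (12) is lower semicontinuous. So $y_\infty$ minimizes it on every compact interval, among Lipschitz curves with the same endpoints in $\mathbb T^n$.

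*Step 2: reduction to the circle.* Write a lift of $y_\infty$ as $\psi\,Ak/a+y^\perp$, where $\psi=k\cdot y_\infty$ and $k\cdot y^\perp=0$. This splitting is orthogonal for $A^{-1}$. The integral in (12) is therefore (10) plus the kinetic energy of $y^\perp$.

Let $\tilde\psi$ be a competitor for $\psi$ on a compact interval. Extend it to a large interval $[-T,T]$ so that it equals $\psi$ modulo $2\pi$ elsewhere. Since $k$ is primitive, the fibres of $\theta\mapsto k\cdot\theta\in\mathbb T$ are connected compact tori. So there is an affine $\tilde y^\perp$, orthogonal to $k$ and with velocity $O(1/T)$, such that $\tilde\psi\,Ak/a+\tilde y^\perp$ has the same endpoints in $\mathbb T^n$ as $y_\infty$.

The kinetic energy of $\tilde y^\perp$ is $O(1/T)$. Letting $T\to\infty$ shows that $\psi$ is a global minimizer of (10). Since $\psi(0)=\phi_*$, this contradicts Lemma 4.

**Case $\lambda_*=\infty$.** Now $\kappa=\varepsilon/\sqrt\delta=\sqrt\delta/\lambda$. Let $\phi_*$ be a minimum point of $\mathcal F$.

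Condition (D) holds for $l\in\Sigma$, uniformly near $(c_*,s_*)$. If $\Sigma$ is finite, this follows from the definition of an active crossing. If $n=2$, then either $\omega$ and $\partial_s\omega$ are independent at $(c_*,s_*)$, or $\omega(c_*,s_*)=0$ and $\Sigma\subset\mathbb Zk$; both alternatives give (D). So Lemma 2 applies on each half of the window.

Use $\sigma=\sqrt\delta\,(t-t_0)$, in which the window is $|\sigma|\le\lambda/\rho$. Put $\mathcal B=\kappa^{-1}(\mathcal A+\varepsilon\int f_0\,dt)$, with $f_0$ and $g$ evaluated at $I=c(t)$. By (3), every curve satisfies

$$C^{-1}\lambda E^2-o(1)\le\mathcal B+\int g\,d\sigma\le C\lambda E^2+o(1).\tag{13}$$

Here $V$ contributes $O(\rho)$, and the terms $\varepsilon^2$ contribute $O(\delta/\rho)$.

We claim that for any sequence of curves,

$$E\to0\ \text{ and }\ k\cdot\theta(t_0)\to\phi\quad\Longrightarrow\quad\int g\,d\sigma\to\mathcal F(\phi).\tag{14}$$

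By Lemma 2 and dominated convergence, we may treat each harmonic separately. If $l\in\Sigma\setminus\mathbb Zk$, then $l\cdot\omega$ stays away from zero, so the contribution tends to zero. If $l\in\mathbb Zk$, then (11) and Lemma 2 show that $|\sigma|\ge T$ contributes $O(T^{-1/2})$. On $|\sigma|\le T$ we have $k\cdot\theta\to\phi+\frac12b\sigma^2$ uniformly. This proves (14).

Take a competitor with $w$ constant and $O(\rho\kappa)$ on each half of the window, and with $k\cdot\theta(t_0)$ a maximum point of $\mathcal F$. It has $\lambda E^2=O(\rho)$. By (13) and (14), its value $\mathcal B$ tends to $-\max\mathcal F$.

For the minimizer, (13) and Lemma 2 then give $\lambda E^2\le C(1+E)$, so $E\to0$. Applying (13) and (14) again yields $-\mathcal F(\phi_*)\le-\max\mathcal F$. This contradicts (9). ∎

## 5. Proof of Theorem A

In cases (a), (b) and (c), the ratio $\lambda$ lies in the compact set $\Lambda=\{1\}$, $[0,1]$ and $[1,\infty]$ respectively. In all three cases $\delta/\kappa\le C^{-1/2}$, where $C\geq1$ is the constant of the theorem.

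**Local data.** For each $(c_*,\lambda_*)\in\mathcal C\times\Lambda$, choose active crossings $(k_i,s_i)$, $1\le i\le n$, with independent $k_i$. In case (b), choose them with unique maximum points. The $s_i$ are distinct by the definition of an active crossing, so we may order them as $0\le s_1<\dots<s_n<1$.

Lemma 5 gives phases $\phi_i$ and a common $\rho$. Choose $\chi_i\in C^\infty(\mathbb T)$ with $\chi_i'=-1$ outside the $\rho$-neighbourhood of $\phi_i$.

By the implicit function theorem, the crossings continue to times $s_i(c)$ for $c$ in a ball about $c_*$. Shrink the ball so that $(c,s_i(c))$ is $\rho/2$-close to $(c_*,s_i)$, and so that the ranges of the functions $s_i$ have disjoint closures in $(-\frac14,\frac54)$. Take the product of the ball of half this radius with the $\rho/2$-neighbourhood of $\lambda_*$. Finitely many such products cover $\mathcal C\times\Lambda$.

**The functional.** For each even $j$, choose a member of this cover containing $(c_j,\lambda)$, and write
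$$c_{j+2}-c_j=\sum_{i=1}^n\eta_ik_i,\qquad\eta_i=O(\kappa/C).$$
Let $c(t)$ pass from $c_j$ to $c_{j+2}$ in $n$ jumps. The $i$-th jump adds $\eta_ik_i$ to the current value $c_-$, at the time $t=(j+s_i(c_-))/\delta$. At that time put
$$V(\theta)=\eta_i\,\chi_i(k_i\cdot\theta).$$

The cover is finite, so the jumps are separated in $s$ by a fixed positive amount. For $C$ large, the windows of Lemma 5 are therefore disjoint, and the hypotheses of Lemmas 1 and 5 hold at every jump.

**Conclusion 1.** Take a minimizer of (5) on $[-N,N]$, with arbitrary endpoints. At every jump whose window lies in $[-N,N]$, Lemma 5 gives $\chi_i'(k_i\cdot\theta)=-1$. So (6) becomes
$$I(t+)-I(t-)=\eta_ik_i-\eta_ik_i=0.$$
Thus, except near $\pm N$, the minimizer is a true orbit of (1). By Lemma 1 it satisfies $I(t)-c(t)=O(\sqrt\varepsilon)$.

As $N\to\infty$, a subsequence converges to an orbit on $\mathbb R$ with the same bound. Since $c(t)-c_j=O(\kappa)$ for $j\le\delta t\le j+1$, conclusion 1 follows.

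**Conclusion 2.** Let $W$ be a $C^1$ solution of (2). By Peano's theorem, through each point $(\theta_0,t_0)$ there passes a solution of
$$\dot\theta=\partial_IH(\theta,c+\partial_\theta W,\delta t).$$
Along this curve, equality holds in Fenchel's inequality
$$L-c\cdot\dot\theta+\alpha_\delta(c)\ge\tfrac d{dt}W(\theta,\delta t).$$
So the curve is a minimizer for the constant class $c$. Choosing $\delta t_0=s_1(c)$ and $k_1\cdot\theta_0=\phi_1$ contradicts Lemma 5, with $V=0$ and $c_\pm=c$. Only one active crossing is needed here.

**Persistence.** In cases (a) and (b) we have $\lambda_*<\infty$. So the whole argument is uniform under perturbations that are globally $C^2$-small.

A perturbation that is small only near $\mathcal C$ can be cut off. For small $\varepsilon$, the cutoff does not affect the orbits constructed above. By Lemma 1, it does not affect a possible invariant torus of class $c\in\mathcal C$ either. ∎

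## 6. Proof of Theorem B

**Step 1: the frequencies.** Let $\xi$ range over the $\mathbb R^n$-valued trigonometric polynomials of degree at most $n+1$. Their values and first derivatives at any $n+1$ distinct points can be prescribed freely. The perturbed frequency is $\tilde\omega=\omega+\xi$. Call $s$ a *multiple resonance* of $c$ if $\tilde\omega(c,s)$ is orthogonal to two independent integer vectors. We claim that for almost every $\xi$:

- (i) every $c$ has at most $n$ multiple resonances;
- (ii) for every $c$, the vectors $\tilde\omega$ and $\partial_s\tilde\omega$ are independent at some $s\in(0,\frac12)$.

For (i), prescribe two resonances at each of $n+1$ distinct times $s_0,\dots,s_n$. This defines a submanifold of codimension $2n+2$ in the variables $(\xi,c,s_0,\dots,s_n)$. There are only $2n+1$ variables other than $\xi$, so its projection to the $\xi$-space is null. Take the countable union over the prescribed resonances.

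For (ii), fix $n+1$ times in $(0,\frac12)$. Dependence at all of them defines a finite union of submanifolds in $(\xi,c)$, of codimension at least $(n+1)(n-1)>n$. Its projection is again null.

Fix an arbitrarily small $\xi$ with both properties.

**Step 2: many crossings.** Let $c_*\in\mathcal C$. By (i) and (ii), some open interval in $(0,\frac12)$ contains no multiple resonance of $c_*$ and has $\tilde\omega$ and $\partial_s\tilde\omega$ independent. At a point of this interval, choose a real vector orthogonal to $\tilde\omega$ but not to $\partial_s\tilde\omega$. By the implicit function theorem, every primitive $k$ in an open cone about this vector has a crossing in the interval.

Choose $3n$ such vectors $k_i$, any $n$ of which are independent. Their crossing times are distinct. They continue to distinct smooth functions $s_i(c)\in(0,\frac12)$ on a closed ball $B$ about $c_*$. Finitely many such balls cover $\mathcal C$.

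**Step 3: unique maxima.** Let $P$ range over the real trigonometric polynomials of a fixed degree, large enough to include all the chosen vectors. Fix one ball $B$, and let $F_i$ be the function $F$ of the crossing $(k_i,s_i(c))$ for $f+P$. We claim that for almost every $P$, there is no $c\in B$ at which $n+1$ of the $F_i$ have more than one maximum point.

Fix $n+1$ indices. Freeze all coefficients of $P$ except the pairs $x_i\in\mathbb R^2$ that multiply $(\cos k_i\cdot\theta,\ \sin k_i\cdot\theta)$ for these indices. Then
$$F_i(\phi)=F_i^0(\phi;c)+x_i\cdot(\cos\phi,\sin\phi).$$
Two distinct maximum points lie in closed arcs $Z,Z'$ with rational endpoints that are strictly separated by either $\cos$ or $\sin$. The function $\max_ZF_i-\max_{Z'}F_i$ is Lipschitz in $(c,x_i)$. In the corresponding coordinate of $x_i$ it is monotone, with slope bounded away from zero. Where it vanishes, that coordinate is therefore a Lipschitz function of $c$ and of the other coordinate.

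So the bad vectors $(x_i)\in\mathbb R^{2n+2}$ lie in countably many Lipschitz images of subsets of $\mathbb R^{2n+1}$. They form a null set, and Fubini's theorem proves the claim.

For such $P$ and any $c\in B$, at most $n$ of the $3n$ crossings occur at multiple resonances, and at most $n$ lack a unique maximum point. At least $n$ remain, so $c$ is strongly scattering. This proves density. Openness is the last assertion of Theorem A.

**Step 4: loops of integrable systems.** Changing $h$ keeps the frozen systems integrable. The change of $f$ is needed only near $\mathcal C$ and for $s\in[0,\frac12]$, and we realize it by changing the charts.

Let $\varphi^s$ and $\tilde\varphi^s$ be the flows, in the time $s$, of $f$ and $f+P$, both cut off outside a neighbourhood of $\mathcal C$. Put $\Psi_s=\varphi^s\circ(\tilde\varphi^s)^{-1}$. Choose a smooth $\zeta:S^1\to\mathbb R$ with $\zeta(s)=s$ on $[0,\frac12]$.

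Then $\Phi_s\circ\Psi_{\zeta(s)}$ is a loop of charts, $C^\infty$-close to $\Phi_s$ when $P$ is small. Since $\Psi_s^{-1}\circ\varphi^s=\tilde\varphi^s$, its generator is $f+P$ near $\mathcal C$ for $s\in[0,\frac12]$. ∎

## 7. Proof of Proposition C

**Part 1.** Put $\mu=\varepsilon\delta^{-3/2}$ and $\Omega(s)=\int_0^s\omega(c,s')\,ds'$. Use the variables
$$y=\theta-\Omega(s)/\delta,\qquad Y=(I-c)/\delta.$$
For bounded $Y$, the equations of motion are
$$\frac{dy}{ds}=A(c,s)Y+O(\delta+\mu),\qquad\frac{dY}{ds}=-\partial_sZ(y,s)+O(\mu),$$
where
$$Z(y,s)=\varepsilon\delta^{-2}\int_0^s\partial_\theta f\big(y+\Omega(s')/\delta,c,s'\big)\,ds'.$$
The errors are uniform in $s$, in any fixed $C^r$ norm in $(y,Y)$.

Lemma 2 with $E=0$ gives $Z=O(\mu)$ in every such norm. So $\tilde Y=Y+Z(y,s)$ satisfies $d\tilde Y/ds=O(\mu)$. For $0\le s\le1$, the flow is therefore $O(\delta+\mu)$-close in $C^r$ to the shear $(y,Y)\mapsto(y+(\int_0^sA)Y,\ Y)$.

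In particular, the cycle map is an exact symplectic $C^r$-small perturbation of
$$(\theta,Y)\mapsto\Big(\theta+\varpi+\big(\textstyle\int_0^1A\big)Y,\ Y\Big),$$
where $\varpi\in[0,2\pi]^n$ represents $\Omega(1)/\delta$.

We use the KAM theorem for maps [2, 9]. It states that, for $r$ large, such a perturbation of a nondegenerate integrable twist map has an invariant Lagrangian graph with a given Diophantine rotation vector, $C^1$-close to the unperturbed one. This is uniform in $\varpi$, which only translates $Y$. The images of this graph under the flow remain graphs, and so they define a $C^1$ solution of (2).

**Part 2.** Along an orbit, $\frac d{ds}\omega(I,s)=\partial_s\omega-A\,\partial_\theta f$. So $|\omega|$ is bounded below, and the argument of $\omega$ turns at a rate bounded above and below. Over one cycle this gives $|\{s:|l\cdot\omega|\le r\}|\le Cr$ for all $l\ne0$.

Apply (7) in the time $\sigma$, with $z=l\cdot\omega(I,s)/\sqrt\delta$, $G=f_l(I,s)$ and $\phi=l\cdot\theta$. Here $\|m\|_2\le C$ and $\phi'-z=O(|l|\sqrt\delta)$. The integrals $\int f_le^{il\cdot\theta}d\sigma$ are thus bounded by a rapidly decaying sequence. Since
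$$\frac{dI}{d\sigma}=-\sqrt\delta\sum_lil\,f_le^{il\cdot\theta},$$
the claim follows. ∎

## 8. Proof of Theorem D

Here and in Section 9 we use two standard facts [10, 13, 14].

**(F1)** The number $\alpha_\delta(c)$ is the maximum of $\int(c\cdot\dot x-L)\,d\mathfrak m$ over *closed* probability measures $\mathfrak m$ on $T\mathbb T^n\times S^1$. These are the measures with $\int(\dot x\cdot\partial_x\varphi+\delta\,\partial_s\varphi)\,d\mathfrak m=0$ for all smooth $\varphi(x,s)$. The maximum is attained at a compactly supported invariant measure whose orbits are minimizers. It also equals $\lim_{T\to\infty}T^{-1}\sup\int_0^T(c\cdot\dot x-L)\,dt$, the supremum being over curves. The analogous statements hold for the frozen systems.

**(F2)** If (2), with a constant $\Lambda$ on the right, has a Lipschitz viscosity subsolution, then $\alpha_\delta(c)\le\Lambda$. If it has a Lipschitz viscosity supersolution, then $\alpha_\delta(c)\ge\Lambda$.

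Fix $\eta>0$. By the continuity assumption, there are smooth functions $g^-\le\partial_sv\le g^+$ with
$$\iint(g^+-g^-)\,d\mu_s\,ds\le\eta.$$
For $s<s'$, the difference $v(x,s')-v(x,s)$ lies between $\int_s^{s'}g^-$ and $\int_s^{s'}g^+$. This holds for almost every $x$, and so for every $x$ by continuity.

It follows that a test function touching $v$ from above has $\partial_s\varphi\le g^+$ at the contact point. One touching from below has $\partial_s\varphi\ge g^-$. Therefore
$$v+\delta^{-1}\int_0^s\big(\Lambda_0-\bar H(c,s')\big)\,ds'$$
is a subsolution for $H-\delta g^+$ and a supersolution for $H-\delta g^-$, both with constant $\Lambda_0$. By (F2),
$$\alpha_\delta[H-\delta g^+]\le\Lambda_0\le\alpha_\delta[H-\delta g^-].$$

Let $\mathfrak m^+$ be a maximizing measure for $H$, and $\mathfrak m^-$ one for $H-\delta g^-$. The Lagrangian of $H-\delta g^\pm$ is $L+\delta g^\pm$. So (F1) gives

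$$\int g^-d\mathfrak m^-\le\frac{\alpha_\delta(c)-\Lambda_0}{\delta}\le\int g^+d\mathfrak m^+.\tag{15}$$

Both measures satisfy $\int(c\cdot\dot x-L)\,d\mathfrak m^\pm\ge\Lambda_0-O(\delta)$. In particular their second moments are bounded. Testing with functions of $s$ alone shows that their $s$-marginal is Lebesgue measure.

Let $\mathfrak m_s\,ds$ be a weak limit of either family as $\delta\to0$. Testing with products $\varphi(x)\zeta(s)$ shows that $\mathfrak m_s$ is closed for almost every $s$. So $\int(c\cdot\dot x-L)\,d\mathfrak m_s\le\bar H(c,s)$. By semicontinuity, the integral of the left side over $s$ is at least $\Lambda_0$.

Hence equality holds for almost every $s$, and $\mathfrak m_s$ is the unique Mather measure. The two sides of (15) thus converge to $\iint g^\pm d\mu_s\,ds$. Let $\eta\to0$. ∎

## 9. Proof of Theorem E

Fix a typical $c$, and start the cycle at a nonresonant value of $s$. We use $\sigma$, $u$ and $E$ from Section 2, over one cycle. If $u$ is bounded uniformly in $\delta$, then (4) gives

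$$-\int L_c\,dt=K(c)+\sqrt\delta\,\big[\mathcal G+o(1)(1+E^2)\big],\qquad\mathcal G=\int\Big(g(\theta,c,s)-\tfrac12A^{-1}u\cdot u\Big)d\sigma.\tag{16}$$

By (F1), $(\alpha_\delta-\Lambda_0)/\delta$ is the largest long-time average, per cycle, of the left side. By Lemma 1, minimizers have bounded $u$.

**Step 1: truncation.** Let $g^N$ be the sum of the harmonics of $g$ that are multiples of primitive vectors with $|k|\le N$. Define $\mathcal G^N$ accordingly. Lemma 2 gives

$$|\mathcal G-\mathcal G^N|\le\eta_N(1+E),\qquad\max(\mathcal G,\mathcal G^N)\le C-E^2/C,\tag{17}$$

where $\eta_N\to0$ and $C$ is independent of $N$ and $\delta$.

By (D), there are finitely many crossings $(k_i,s_i)$ with $|k_i|\le N$. Their times are distinct because $c$ is typical. Put $R_N=\sum_i\mathcal R(a_i,b_i,F_i)$. Constant test functions $\psi$ and (9) show that a term of this sum is positive if $F_i\not\equiv0$. It is zero otherwise.

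For fixed $N$ we prove two statements as $\delta\to0$.

- **(U)** For curves with $E$ bounded, $\limsup\mathcal G^N\le R_N$.
- **(L)** For each $\eta\in(0,1)$ there are curves that close up after one cycle, have bounded $u$, and satisfy $\liminf\mathcal G^N\ge R_N-\eta$.

These imply the theorem. Indeed, (L) and (17) give $R_N\le C$, so $R_N$ increases to $R(c)<\infty$. By (17), the curves in (L) have $E$ bounded independently of $N$, so the truncation error is $O(\eta_N)$. Repeating these curves periodically gives the lower bound for $\alpha_\delta$.

For the upper bound, (17) shows that the bracket in (16) is negative when $E$ exceeds a fixed constant. For the remaining curves we apply (U) and let $N\to\infty$.

**Step 2: localization.** Put $\sigma_i=s_i/\sqrt\delta$ and $J_i=[\sigma_i-T,\sigma_i+T]$. Outside the windows that belong to a given $k$, transversality gives $|k\cdot\omega|\ge T\sqrt\delta/C_N$ for small $\delta$. So for bounded $E$, Lemma 2 yields

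$$\int g^Nd\sigma=\sum_i\int_{J_i}F_i(k_i\cdot\theta)\,d\sigma+O_N(T^{-1/2})+o(1).\tag{18}$$

Define $\psi_i$ on $[-T,T]$ by $\psi_i(0)=k_i\cdot\theta(\sigma_i)$ and $\psi_i'(r)=k_i\cdot u(\sigma_i+r)$. Then, uniformly on $[-T,T]$,
$$k_i\cdot\theta(\sigma_i+r)=\psi_i(r)+\tfrac12b_ir^2+o(1).$$

**Step 3: proof of (U).** Discard the kinetic energy outside the windows. On $J_i$ use
$$A^{-1}u\cdot u\ge\frac{(k_i\cdot u)^2}{Ak_i\cdot k_i}=\frac{\psi_i'^2}{a_i+o(1)}.$$
Extend $\psi_i$ to $\mathbb R$ by constants. By (8), this changes the potential integral by $O(T^{-1/2})$. So (18) gives $\limsup\mathcal G^N\le R_N+O_N(T^{-1/2})$. Let $T\to\infty$.

**Step 4: proof of (L).** By (8), the functional defining $\mathcal R$ is continuous in $(\psi(0),\psi')\in\mathbb R\times L^2$. So we can choose nearly optimal $\psi_i$ whose derivatives are bounded and compactly supported. Take $T$ large enough that $[-T,T]$ contains these supports.

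On $J_i$, define the curve by $k_i\cdot\theta(\sigma_i)=\psi_i(0)$ and
$$u(\sigma_i+r)=\psi_i'(r)\,A(c,s_i)k_i/a_i.$$
The gaps between the windows have length of order $\delta^{-1/2}$. We can therefore join the pieces, and close up the curve, with $u$ constant and $O(\sqrt\delta)$ on each gap. The gaps carry kinetic energy $O(\sqrt\delta)$. For $T$ large, (18) and (8) give (L). ∎

### The original coordinates

We finally check that Theorem E computes the $\alpha$-function used in [10, 18]. The argument is a local form of the symplectic invariance of $\alpha$ (compare [7]).

Let $H(x,p,s)$ be as in Section 1.3, and integrable near the class $c$. That is, for $I$ near $c$ there is a smooth $v(I,x,s)$ such that $H(x,I+\partial_xv,s)=h(I,s)$ and $x\mapsto\theta=x+\partial_Iv$ is a diffeomorphism. Differentiating twice in $I$ and averaging in $\theta$ shows that $\partial_I^2h>0$.

The generating function $I\cdot x+v$ transforms $H$ into (1), with $\varepsilon=\delta$ and $f=\partial_sv$. Extend $(h,f)$ from a neighbourhood of $c$ to a system. **The two functions $\alpha_\delta(c)$ agree for small $\delta$.**

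To see this, note that the transformation changes $c\cdot\dot x-L$ by a total time derivative. By (F1), it suffices to show that the maximizing invariant measures of both Hamiltonians lie in the chart. For (1), this is Lemma 1.

For the original Hamiltonian, make the global change of variables
$$y=x+\partial_Iv(c,x,s),\qquad p=c+\partial_xv(c,x,s)+(\partial_xy)^Tq,$$
which preserves minimizers. The Hamiltonian becomes
$$h(c,s)+\omega(c,s)\cdot q+Q(y,q,s)+\delta f(y,c,s)+\delta\,q\cdot\partial_sy,$$
where $Q$ is uniformly convex and vanishes to second order at $q=0$.

The comparison in Lemma 1 gives $\int_J|q|^2dt\le C\sqrt\delta$ on every interval $J$ of length $\delta^{-1/2}$. Also $|\dot q|\le C(|q|^2+\delta)$ as long as $|q|\le1$. Hence $|q|\le C\sqrt\delta$ along minimizers, as required.
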